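# Wave operators on lattices and in periodic media are bounded on $L^p$ only for $p=2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Yajima's theorem on the $L^p$-boundedness of wave operators has no analogue on $\mathbb Z^d$ for $d\ge2$. For every nonzero real summable potential, the wave operators are unbounded on $\ell^p$ for every $p\ne2$. The same holds on $\mathbb R^d$, $d\ge2$, for every nonzero bounded, compactly supported perturbation of every smooth nonconstant periodic potential. The failure persists away from thresholds, and no other intertwining operator can replace the wave operators. The proof uses a Besicovitch set to show that an $L^p$ bound forces an extra conservation law on the scattering.

## 1. Introduction

For $H=H_0+V$ put
$$W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0},\qquad S=W_+^*W_- .$$
We call a bounded operator $\Omega$ on $L^2$ *$L^p$-bounded* if $\|\Omega f\|_p\le C\|f\|_p$ on $L^2\cap L^p$. Since $f(H)P_{ac}(H)=W_\pm f(H_0)W_\pm^*$, such bounds for $W_\pm$ transfer estimates from $H_0$ to $H$.

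### Previous results

For $H_0=-\Delta$ on $\mathbb R^d$, Yajima [1] proved $L^p$-boundedness for sufficiently smooth, decaying potentials with regular zero energy. The range is $1\le p\le\infty$ if $d\ge3$, and $1<p<\infty$ if $d=2$. Cheng, Miao and Yao [2] recently resolved endpoint questions left open by this theory. Cheng, Huang, Soffer and Wu [3] treated finite rank perturbations. The known failures for $1<p<\infty$ come from threshold singularities, from rough or singular potentials (see [4]), or from slow decay (Hoshiya and Taira [5]).

On lattices the known results are one-dimensional and, for $1<p<\infty$, positive. Cuccagna [6] proved $\ell^p$ bounds for $-\Delta+V$ on $\mathbb Z$. Huang and Yao [7] did so for $\Delta^2+V$ on $\mathbb Z$, and they record that [6] was the only earlier lattice result. I know of no result for $p\ne2$ on $\mathbb Z^d$ with $d\ge2$, or for a nonconstant periodic background with $d\geq 2$.

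### New results

Let $E_0$ and $E$ be the spectral measures of $H_0$ and $H$. An *intertwiner* is a bounded operator $\Omega$ on $L^2$ with $e^{-itH}\Omega=\Omega e^{-itH_0}$ for all $t$. It *covers* a nonempty open interval $\mathcal I'$ if the closure of its range contains $\operatorname{Ran}E(\mathcal I')P_{ac}(H)$. For example, $W_\pm\chi(H_0)$ covers $\mathcal I'$ if $\chi$ is a bounded Borel function without zeros in $\mathcal I'$.

**Theorem 1.** Let $d\ge2$ and $H_0=-\Delta$ on $\ell^2(\mathbb Z^d)$. Let $V\ne0$ be real, and assume one of the following:

- (a) $V\in\ell^1(\mathbb Z^d)$;
- (b) $|V(x)|\le C\langle x\rangle^{-1-\epsilon}$ for some $\epsilon>0$, and $V$ does not change sign outside a finite set.

Let $p\in[1,\infty]$, $p\neq2$. Then none of $W_+,W_-,S$ is $\ell^p$-bounded. Moreover, no intertwiner covering a subinterval of $(0,2)$ is $\ell^p$-bounded.

**Theorem 2.** Let $d\ge2$ and $H_0=-\Delta+U$ on $L^2(\mathbb R^d)$, where $U$ is real, smooth, nonconstant and periodic with respect to a full-rank lattice $\Gamma$. Put $\lambda_0=\min\sigma(H_0)$. Let $V\neq 0$ be a real, compactly supported element of $L^\infty$.

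Let $p\in[1,\infty]$, $p\ne2$. Then none of $W_+,W_-,S$ is $L^p$-bounded. Moreover, for some $\delta=\delta(U)>0$, no intertwiner covering a subinterval of $(\lambda_0,\lambda_0+\delta)$ is $L^p$-bounded.

By duality the adjoints $W_\pm^*$ are unbounded too. By interpolation with $L^2$, the weak type $(1,1)$ bound fails. Neither theorem assumes smallness or the absence of eigenvalues and resonances. The two energy intervals contain no thresholds, and the Fermi surfaces there are strictly convex.

If $V$ has the decay in (b) but satisfies neither (a) nor the sign condition, I prove less: an $\ell^p$ bound for $W_+$ or $W_-$ with $p\ne 2$ forces $S=1$ (Proposition 5). I do not know whether such a $V$ can have $S=1$.

### Method and credits

The strategy comes from [3]. There the Aronszajn–Krein formula expresses $W_\pm-1$ through a model operator and an energy-dependent coefficient, which in rank one is $\alpha/(1+\alpha F^\mp)$. A classical singular integral, the Hilbert transform, appears in the far field of the model. Unboundedness on $L^1$ is then decided by whether the singular term is actually present.

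We follow the same two steps. In our settings the Fermi surfaces at different energies are not homothetic, and the far-field obstruction becomes that of Fefferman's ball multiplier theorem [8]; compare Kenig and Tomas [9]. This is the content of Section 3. The coefficient of the obstruction is the Aronszajn–Krein operator on the energy shell, namely $S(\lambda)-1$. Sections 4 and 5 show that it cannot vanish on the energy intervals above.

For the second step we continue the scattering amplitude analytically in the energy, as in Grinevich and Novikov's treatment of the Euclidean forward amplitude [10]. For finitely supported lattice potentials, nontriviality of $S$ also follows from Isozaki and Korotyaev [11].

## 2. Setting and quoted facts

### 2.1 Bloch waves

In each setting we fix an open interval $\mathcal I$, an open set $O\subset\mathbb R^d$, an analytic function $h:O\to\mathcal I$ without critical points, and solutions $\psi_\xi(x)=e^{ix\cdot\xi}u_\xi(x)$ of $H_0\psi_\xi=h(\xi)\psi_\xi$.

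*Lattice.* Take
$$h(\xi)=\sum_{j=1}^d(2-2\cos\xi_j),\quad u_\xi=1,\quad \mathcal I=(0,4d),\quad O=\{\xi\in(-\pi,\pi)^d:\nabla h\ne0\}.$$

*Periodic case.* Give $\mathbb T=\mathbb R^d/\Gamma$ total measure one, and let $\Gamma^*$ be the dual lattice. The operator $H_0$ is absolutely continuous [12, §XIII.16]. Let $h(\xi)$ be the lowest eigenvalue of $(-i\nabla+\xi)^2+U$ on $\mathbb T$. It is even and attains its minimum $\lambda_0$ only on $\Gamma^*$. Near $0$ it is a simple eigenvalue, and $\nabla^2h(0)>0$ [13].

Thus $h$ and an eigenfunction $u_\xi\in C(\mathbb T)$, normalized in $L^2$ for real $\xi$, are holomorphic near $0\in\mathbb C^d$. Take $\mathcal I=(\lambda_0,\lambda_0+\delta)$ and $O=\{\xi\text{ near }0:h(\xi)\in\mathcal I\}$. We choose $\delta$ so small that $\mathcal I$ meets no other band and $O$ lies in a ball about $0$ on which $h$ is analytic and $\nabla^2h>0$.

In both cases
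$$\Phi a=(2\pi)^{-d/2}\int_Oa(\xi)\psi_\xi\,d\xi$$
is unitary from $L^2(O)$ onto $\operatorname{Ran}E_0(\mathcal I)$, and $H_0\Phi a=\Phi(ha)$. Give $\Sigma_\lambda=\{\xi\in O:h(\xi)=\lambda\}$ the measure $d\sigma/|\nabla h|$, so that $L^2(O)=\int^\oplus_{\mathcal I}L^2(\Sigma_\lambda)\,d\lambda$.

### 2.2 The scattering matrix

Let $v=|V|^{1/2}$ and $J=\operatorname{sgn}V$. Write $R_0(z)=(H_0-z)^{-1}$ and $R(z)=(H-z)^{-1}$. On $L^2(\{V\ne0\})$ put $M(z)=J+vR_0(z)v$. The Aronszajn–Krein formula, in arbitrary rank, reads
$$V-VR(z)V=vM(z)^{-1}v. \tag{2.1}$$
Define $Z_\lambda$, with values in $L^2(\Sigma_\lambda)$, by $(Z_\lambda y)(\xi)=(2\pi)^{-d/2}\int\overline{\psi_\xi}\,vy$. On the lattice the integral is a sum.

We use the following standard results of trace class and smooth scattering theory [14, Chapters 4–7]; for the periodic case see also [15]. They hold in the setting of Theorem 2. They also hold on $\mathbb Z^d$ if $V\in\ell^1$ or $|V|\le C\langle x\rangle^{-1-\epsilon}$.

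*The wave operators exist, with $W_\pm^*W_\pm=1$ and $W_\pm W_\pm^*=P_{ac}(H)$. For a.e. $\lambda\in\mathcal I$, the norm limit $M(\lambda)=M(\lambda+i0)$ exists and is invertible, the operators $M(\lambda)-J$ and $Z_\lambda$ are compact, and the fibre of $\Phi^*S\Phi$ is*
$$S(\lambda)=1-2\pi i\,Z_\lambda M(\lambda)^{-1}Z_\lambda^*. \tag{2.2}$$

If $V$ is integrable, then $\xi\mapsto v\psi_\xi$ is continuous into $L^2$, so $S(\lambda)-1$ has a continuous kernel. Hence, whenever (2.2) holds,
$$S(\lambda)=1\quad\Longrightarrow\quad\langle M(\lambda)^{-1}v\psi_\xi,v\psi_\eta\rangle=0\ \text{ for all }\xi,\eta\in\Sigma_\lambda. \tag{2.3}$$

## 3. An $L^p$ bound forces a conservation law

Where the Hessian of $h$ is invertible, set
$$Q=\big\langle(\nabla^2h)^{-1}\nabla h,\nabla h\big\rangle .$$
Let
$$G=\{\xi\in O:\det\nabla^2h\ne0,\ dh\wedge dQ\ne0\}.$$
For $h=|\xi|^2$ we have $Q=2h$, so $G$ is empty. In both of our settings $G$ will turn out to have full measure.

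**Theorem 3.** Assume that $O\setminus G$ is null. Let $\Omega$ be bounded on $L^2$ and $L^p$-bounded for some $p\ne2$. Suppose that $e^{itH_0}\Omega e^{-itH_0}$ converges weakly to $B$ as $t\to+\infty$, or as $t\to-\infty$. Then $\Phi^*B\Phi$ commutes with multiplication by $\mathbf 1_{\{Q<c\}}$ for every $c\in\mathbb R$.

We need a form of Besicovitch's construction. For finitely many real numbers $s_k$ and nonempty bounded open intervals $I_k$, put
$$N(y,\tau)=\sum_k\mathbf 1_{I_k}(y-s_k\tau),\qquad m=\sum_k|I_k|.$$
Thus $N$ counts the strips $\{y-s_k\tau\in I_k\}$ through a point, and $\int N\,dy=m$ for every $\tau$.

**Lemma 4.** Let $D,D'$ be disjoint compact intervals and let $\eta>0$. There is a family of strips such that
$$N\le1\ \text{ on }\mathbb R\times D',\qquad |\{N>0\}\cap(\mathbb R\times D)|\le\eta m .$$

*Proof.* We use the binary construction, as in Keich [16]. An affine change of $\tau$ preserves the class of families and the value of $m$, and it multiplies areas by a constant. So we may assume $D\subset[0,1]$ and $D'\subset[1+\gamma,\infty)$ with $0<\gamma\le1$.

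Let $w_j(\tau)=2^{-j}(\tau-j/n)$ for $1\le j\le n$. For each $e\in\{0,1\}^n$ take the strip
$$0<y-\sum_{j=1}^ne_jw_j(\tau)<\gamma2^{-n}.$$
Then $m=\gamma$.

For $\tau\ge1+\gamma$ we have $w_j\ge2w_{j+1}>0$. Hence $w_k-\sum_{j>k}w_j\ge w_n\ge\gamma2^{-n}$ for every $k$, and the strips are disjoint there.

For $\tau\in[(k-1)/n,k/n]$ we have
$$\sum_{j\ge k}|w_j|\le \frac1n\sum_{j\ge k}2^{-j}(j-k+1)\le\frac{2^{2-k}}n .$$
Group the strips according to $e_1,\dots,e_{k-1}$. The section of their union at this $\tau$ has length at most $2^{k-1}(2^{2-k}/n+2^{-n})$. Integrating over $[0,1]$ gives area at most $3/n$. Take $n\ge 3/(\eta\gamma)$. ∎

*Proof of Theorem 3.* By interpolation we may assume $1<p<\infty$. Put $p_1=p$ and $p_2=p/(p-1)$. The limit $B$ commutes with $e^{isH_0}$ for all $s$, and hence with $E_0$.

Call an open ball $P$ a *patch* if $\overline P$ has a neighbourhood in $G$ on which $\nabla h$ is a diffeomorphism and $(h,Q)$ extends to a coordinate system $(h,Q,z)$, $z\in\mathbb R^{d-2}$. Every point of $G$ lies in arbitrarily small patches.

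Let $\xi_P$ be the inverse of $\nabla h|_P$. For $a\in C_c^\infty(P)$, extend $a\circ\xi_P$ by zero to $\mathbb R^d$. For $|t|\ge1$ we have
$$|(e^{-itH_0}\Phi a)(x)|\le C_P|t|^{-d/2}|a(\xi_P(x/t))|+C_a|t|^{-d/2-1}\langle x/t\rangle^{-d-1}, \tag{3.1}$$
where $C_P$ does not depend on $a$. This is stationary phase when $x/t$ is near $\nabla h(\operatorname{supp}a)$, and integration by parts otherwise. The estimate is uniform in $x$ because all $\xi$-derivatives of $u_\xi(x)$ are bounded uniformly in $x$.

Fix patches $P_1,P_2$ such that the intervals $D_j=Q(\overline{P_j})$ are disjoint, and fix $a_j\in C_c^\infty(P_j)$. Write
$$\langle BE_0(d\lambda)\Phi a_1,\Phi a_2\rangle=\beta(\lambda)\,d\lambda,\qquad\beta\in L^1(\mathbb R).$$
We show that $\beta=0$ a.e. Below, $C$ depends only on $H_0$, $\Omega$, $p$, the $P_j$ and the $a_j$.

**Step 1: the large-time limit.** Take finitely many real $\phi_k\in C_c^\infty(\mathbb R)$ and numbers $r_k>0$, and set
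$$f_{jk}(t)=e^{-i(t/r_k)H_0}\Phi(\phi_k(h)a_j).$$
By the definition of $B$,
$$\langle\Omega f_{1k}(t),f_{2k}(t)\rangle\to\int\phi_k^2\,\beta .$$
By the Marcinkiewicz–Zygmund theorem, an $L^p$-bounded operator is also bounded on $L^p(\ell^2)$. With the Cauchy–Schwarz and Hölder inequalities this gives
$$\Big|\sum_k\langle\Omega f_{1k},f_{2k}\rangle\Big|\le C\prod_{j=1}^2\Big\|\Big(\sum_k|f_{jk}|^2\Big)^{1/2}\Big\|_{p_j}.$$
Define continuous, compactly supported functions on $\mathbb R^d$ by
$$F_j(w)=\Big(\sum_kr_k^d\,\big|(\phi_k(h)a_j)(\xi_{P_j}(r_kw))\big|^2\Big)^{1/2}.$$
By (3.1), the $j$-th norm above is at most $|t|^{d/p_j-d/2}(C\|F_j\|_{p_j}+o(1))$. On $\mathbb Z^d$ this uses the convergence of Riemann sums. The two powers of $|t|$ cancel, so
$$\Big|\sum_k\int\phi_k^2\,\beta\Big|\le C\|F_1\|_{p_1}\|F_2\|_{p_2}. \tag{3.2}$$
By approximation from below, (3.2) also holds when the $\phi_k$ are indicators of bounded open intervals.

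**Step 2: localization at one energy.** Fix a Lebesgue point $\lambda$ of $\beta$ and a family of strips $(s_k,I_k)$. In (3.2) take
$$\phi_k=\mathbf 1_{\lambda+\varepsilon I_k},\qquad r_k=1-\varepsilon s_k,$$
and let $\varepsilon\downarrow0$. The left side equals $\varepsilon m|\beta(\lambda)|+o(\varepsilon)$.

For small $\varepsilon$, the function $F_j$ is supported in a fixed compact subset of $\nabla h(P_j)$. Write $w=\nabla h(\xi)$ there. The derivative of $\xi_{P_j}$ is $(\nabla^2h)^{-1}$, so
$$h(\xi_{P_j}(r_kw))=h(\xi)-\varepsilon s_kQ(\xi)+O(\varepsilon^2).$$
In the coordinates $y=(h(\xi)-\lambda)/\varepsilon$, $\tau=Q(\xi)$ and $z$, we obtain
$$F_j^2\le2\|a_j\|_\infty^2\sum_k\mathbf 1\{\operatorname{dist}(y-s_k\tau,I_k)\le C'\varepsilon\},\qquad dw\le C\varepsilon\,dy\,d\tau\,dz .$$
Here $\tau\in D_j$, the variable $z$ ranges over a fixed bounded set, and only $C'$ depends on the strips. By dominated convergence,
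$$\limsup_{\varepsilon\downarrow0}\varepsilon^{-1/p_j}\|F_j\|_{p_j}\le C\|N^{1/2}\|_{L^{p_j}(\mathbb R\times D_j)}.$$
Since $1/p_1+1/p_2=1$, we conclude that
$$m|\beta(\lambda)|\le C\,\|N^{1/2}\|_{L^{p_1}(\mathbb R\times D_1)}\|N^{1/2}\|_{L^{p_2}(\mathbb R\times D_2)}, \tag{3.3}$$
with $C$ independent of the strips.

**Step 3: the Besicovitch set.** One of $p_1,p_2$ is less than $2$; call it $q$. Let $D$ be the corresponding interval and $D'$ the other one. For the strips of Lemma 4, Hölder's inequality and disjointness give
$$\|N^{1/2}\|_{L^q(\mathbb R\times D)}\le(m|D|)^{1/2}(\eta m)^{1/q-1/2},\qquad \|N^{1/2}\|_{L^{q'}(\mathbb R\times D')}=(m|D'|)^{1/q'}.$$
So (3.3) yields $|\beta(\lambda)|\le C\eta^{1/q-1/2}$ for every $\eta>0$. Therefore $\beta=0$ a.e., and $\langle B\Phi a_1,\Phi a_2\rangle=0$.

Finally, let $G_\pm=G\cap\{\pm(Q-c)>0\}$. These two open sets cover $O$ up to a null set, because $dQ\ne0$ on $G$. By partitions of unity and density, both off-diagonal blocks of $\Phi^*B\Phi$ on $L^2(G_-)\oplus L^2(G_+)$ vanish. ∎

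**Proposition 5.** Assume that $O\setminus G$ is null, let $V$ be as in §2.2, and let $p\ne2$. If an intertwiner covering $\mathcal I'\subset\mathcal I$ is $L^p$-bounded, then $S(\lambda)=1$ for a.e. $\lambda\in\mathcal I'$. If $S$ is $L^p$-bounded, then $S(\lambda)=1$ for a.e. $\lambda\in\mathcal I$.

*Proof.* We first show that a bounded operator $T=\int^\oplus T(\lambda)\,d\lambda$ with compact fibres is zero if it commutes with every $\mathbf 1_{\{Q<c\}}$.

For a.e. $\lambda$, the fibre $T(\lambda)$ commutes with these projections for all rational $c$, and $\Sigma_\lambda\setminus G$ is null in $\Sigma_\lambda$. Since $dh\wedge dQ\ne0$ on $G$, every level set of $Q$ in $\Sigma_\lambda$ is then null. So multiplication by $Q$ has no eigenvector in $L^2(\Sigma_\lambda)$. If $T(\lambda)\ne0$, the compact operator $T(\lambda)^*T(\lambda)$ has a nonzero finite-dimensional eigenspace. This space reduces $Q$ and therefore contains an eigenvector of $Q$, a contradiction.

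Now let $\Omega$ be the intertwiner. As $t\to\pm\infty$,
$$\langle e^{itH_0}\Omega e^{-itH_0}f,g\rangle=\langle\Omega f,e^{itH}e^{-itH_0}g\rangle\to\langle W_\pm^*\Omega f,g\rangle .$$
So Theorem 3 applies to both operators $B_\pm=W_\pm^*\Omega$. By completeness, $B_+-B_-=(S-1)B_-$. This operator commutes with $E_0$, and its fibres over $\mathcal I$ are compact by (2.2). Hence
$$E_0(\mathcal I)(S-1)W_-^*\Omega=0 .$$
The closure of $\operatorname{Ran}\Omega$ contains $W_-\operatorname{Ran}E_0(\mathcal I')$, so $(S-1)E_0(\mathcal I')=0$.

For the last assertion, apply Theorem 3 with $\Omega=B=S$ and take $T=\Phi^*(S-1)\Phi$. ∎

## 4. The lattice: proof of Theorem 1

Here $Q=2\sum_j\sin^2\xi_j/\cos\xi_j=h-2d+2\sum_j\sec\xi_j$. The coefficient of $d\xi_1\wedge d\xi_2$ in $dh\wedge dQ$ is
$$4\sin\xi_1\sin\xi_2\,(\sec^2\xi_2-\sec^2\xi_1),$$
which is nonzero a.e. Thus $O\setminus G$ is null. Theorem 1 follows from Proposition 5 and the next result.

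**Proposition 6.** Let $V$ be real and satisfy (a) or (b). If $S(\lambda)=1$ a.e. on a nonempty open interval $\mathcal I'\subset(0,2)$, then $V=0$.

*Proof in case (a).* Write $x=(x_1,x')$ and $c(\eta)=\sum_{j=2}^d(2-2\cos\eta_j)\ge0$. For $\zeta$ in the half-disc $\mathbb D_+=\{|\zeta|<1,\ \operatorname{Re}\zeta>0\}$ put
$$z=2-\zeta-\zeta^{-1}\notin[0,\infty),\qquad w=\zeta+\zeta^{-1}+c(\eta)\notin[-2,2].$$
Define $\rho$ by $\rho+\rho^{-1}=w$ and $|\rho|<1$. Integrating the Fourier representation of $R_0(z)$ in $\xi_1$ gives
$$g(\zeta;x):=\zeta^{-x_1}R_0(z)(x,0)=\int_{[-\pi,\pi]^{d-1}}e^{ix'\cdot\eta}\,\frac{\zeta^{-x_1}\rho^{|x_1|}}{\rho^{-1}-\rho}\,\frac{d\eta}{(2\pi)^{d-1}}. \tag{4.1}$$

We have $|\rho|+|\rho|^{-1}=\frac12(|w-2|+|w+2|)$, which is even and convex in $\operatorname{Re}w$. Since $\operatorname{Re}(\zeta+\zeta^{-1})>0$ and $c\ge0$, it follows that $|\rho|\le|\zeta|$. Also $|\rho^{-1}-\rho|^2=|w-2||w+2|\ge|c(\eta)-z|$. Therefore
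$$\sup_x|g(\zeta;x)|\le\int|c(\eta)-z|^{-1/2}\,d\eta. \tag{4.2}$$

Consider the arc $A=\{e^{i\theta}:0<\theta<\pi/2\}$. As $\zeta\to e^{i\theta}\in A$, the point $z$ tends to $\lambda=2-2\cos\theta\in(0,2)$ from the upper half-plane. The right side of (4.2) is locally bounded on $\mathbb D_+\cup A$, because $c$ has no critical value in $(0,2)$. Each $g(\cdot\,;x)$ is continuous up to $A$, because $R_0(z)(x,0)$ is a Cauchy integral whose density is smooth on $(0,2)$.

Let $K(\zeta)$ have kernel $v(x)g(\zeta;x-y)v(y)$. Since $v\in\ell^2$, dominated convergence shows that $K$ is holomorphic on $\mathbb D_+$ and continuous up to $A$, in Hilbert–Schmidt norm.

As $\zeta\downarrow0$ along the real axis, $\rho/\zeta\to1$ uniformly in $\eta$. By (4.1), $\zeta^{-1}g(\zeta;x)$ is uniformly bounded and converges to $\mathbf 1\{x_1\ge0,\ x'=0\}$. Hence $K(\zeta)=\zeta K_0+o(\zeta)$, where $K_0$ has kernel $v(x)\mathbf 1\{x_1\ge y_1,\ x'=y'\}v(y)$. In particular $J+K(\zeta)$ is invertible for small $\zeta>0$. By the analytic Fredholm theorem,
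$$f(\zeta)=\langle(J+K(\zeta))^{-1}v,v\rangle$$
is meromorphic on $\mathbb D_+$.

On the arc, $J+K(e^{i\theta})=\overline{\psi_\xi}\,M(\lambda)\,\psi_\xi$ with $\xi=(\theta,0,\dots,0)\in\Sigma_\lambda$. Choose a point of $A$ at which $\lambda\in\mathcal I'$ and $M(\lambda)$ is invertible. Near this point $f$ is holomorphic and continuous up to $A$, and by (2.3) it vanishes on $A$. The reflection principle gives $f\equiv0$.

On the other hand, as $\zeta\downarrow0$,
$$f(\zeta)=\sum_xV(x)-\zeta\langle K_0Jv,Jv\rangle+o(\zeta),$$
and
$$\langle K_0Jv,Jv\rangle=\sum_{x'=y',\ x_1\ge y_1}V(x)V(y)=\frac12\sum_xV(x)^2+\frac12\sum_{x'}\Big(\sum_{x_1}V(x_1,x')\Big)^2 .$$
This coefficient must vanish, so $V=0$.

*Proof in case (b).* Fix $\lambda\in\mathcal I'$ at which the facts in §2.2 hold and $S(\lambda)=1$, and drop $\lambda$ from the notation. Then $ZM^{-1}Z^*=0$. So every $y=M^{-1}Z^*a$ satisfies
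$$\langle My,y\rangle=\langle a,ZM^{-1}Z^*a\rangle=0 .$$
By the sign condition, $M$ equals $\pm1$ plus a compact operator. Thus $\langle My_n,y_n\rangle\to\pm1$ along every infinite orthonormal sequence. It follows that $M^{-1}Z^*$, and hence $Z$, has finite rank.

The range of $Z$ contains $e^{-ix\cdot\xi}|_{\Sigma_\lambda}$ whenever $V(x)\ne0$. These functions all have the same positive norm. They tend weakly to zero as $|x|\to\infty$, because $\Sigma_\lambda$ has positive curvature: all $\cos\xi_j>0$ on it. A finite-dimensional space can therefore contain them for only finitely many $x$. So $V$ has finite support, and case (a) applies. ∎

## 5. Periodic media: proof of Theorem 2

We quote the theory of positive Bloch solutions, due to Agmon and Pinsky; see [17] and [18, §2].

*For each $\kappa\in\mathbb R^d$ there is a unique real $\Lambda(\kappa)$ for which $H_0\varphi=\Lambda(\kappa)\varphi$ has a solution $\varphi_\kappa=e^{\kappa\cdot x}b_\kappa$ with $b_\kappa>0$ periodic. It is an algebraically simple eigenvalue of the corresponding operator on $\mathbb T$, and $\Lambda$ is concave.*

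Normalize $\|b_\kappa\|_{L^2(\mathbb T)}=1$. By simplicity, $\Lambda$ and $b_\kappa$ are real analytic in $\kappa$. For small $\kappa$ we have $\Lambda(\kappa)=h(-i\kappa)$, and $\varphi_\kappa$ is a nonzero multiple of $\psi_{-i\kappa}$.

With $\mu(\kappa)=\Lambda(\kappa)+|\kappa|^2$, the equation for $b=b_\kappa$ is
$$-\Delta b-2\kappa\cdot\nabla b+Ub=\mu b. \tag{5.1}$$
Call a unit vector $\omega$ *irrational* if $\omega\cdot n\ne0$ for all $n\in\Gamma^*\setminus\{0\}$. Such vectors are dense in the sphere. The next lemma uses the large-drift argument of Berestycki, Hamel and Nadirashvili [19].

**Lemma 7.**

1. $|\mu|\le\|U\|_\infty$.
2. If $|\kappa|\to\infty$ and $\kappa/|\kappa|$ tends to an irrational $\omega$, then $b_\kappa\to1$ in $L^2(\mathbb T)$ and $\mu(\kappa)\to\int_{\mathbb T}U$.
3. There is a hyperplane through $0$ on which $\sup\mu<\int_{\mathbb T}U$.

*Proof.* Integrating (5.1) gives $\mu=\int Ub\big/\int b$, which proves part 1.

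Multiplying (5.1) by $b$ and integrating gives $\|\nabla b\|_2^2\le2\|U\|_\infty$. So the family $b_\kappa$ is precompact in $L^2(\mathbb T)$. Dividing (5.1) by $|\kappa|$ shows that any limit $b$ in part 2 satisfies $\omega\cdot\nabla b=0$. Such a limit is constant, nonnegative and of norm one. This proves part 2.

For part 3, choose $n\in\Gamma^*\setminus\{0\}$ and $\alpha\in\mathbb R$ with $\int U\cos(n\cdot x+\alpha)<0$. This is possible because $U$ is nonconstant. Let $w=1+\varepsilon\cos(n\cdot x+\alpha)$ and $\kappa\perp n$. Multiply (5.1) by $w^2/b$ and integrate. The drift term $\int w^2\,\kappa\cdot\nabla\log b$ vanishes, because $\kappa\cdot\nabla w=0$. Also $\nabla b\cdot\nabla(w^2/b)\le|\nabla w|^2$. Hence
$$\mu(\kappa)\le\frac{\int(|\nabla w|^2+Uw^2)}{\int w^2}=\int U+2\varepsilon\int U\cos(n\cdot x+\alpha)+O(\varepsilon^2),$$
uniformly for $\kappa\perp n$. Take $\varepsilon>0$ small. ∎

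**Lemma 8.** The set $O\setminus G$ is null.

*Proof.* By analyticity it suffices to show that $dh\wedge dQ$ does not vanish identically near $0$. Suppose that it does. Let $h_m$ denote the homogeneous Taylor terms of $h$ at $0$.

We claim that $h$ is a power series in $h_2$. The definition of $Q$ is invariant under linear changes of variables, so for this claim we may assume $h_2=|\xi|^2$. If the claim fails, then
$$h=g+h_m+O(|\xi|^{m+1}),$$
where $m\ge3$, $g$ is a radial polynomial, and $h_m$ is not radial. Consequently
$$\nabla h=\nabla g+\nabla h_m+O(|\xi|^m),\qquad(\nabla^2h)^{-1}=(\nabla^2g)^{-1}-\tfrac14\nabla^2h_m+O(|\xi|^{m-1}).$$
Let $Q_g=2|\xi|^2+O(|\xi|^4)$ be the radial function obtained by putting $g$ in place of $h$ in the definition of $Q$. Euler's identity gives
$$Q=Q_g+\big(2m-m(m-1)\big)h_m+O(|\xi|^{m+1}).$$
Since $dg\wedge dQ_g=0$, we obtain
$$dh\wedge dQ=-(m-1)(m-2)\,d|\xi|^2\wedge dh_m+O(|\xi|^{m+1}).$$
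The leading term has degree $m$. It is nonzero because $h_m$ is not constant on the connected unit sphere. This contradiction proves the claim.

It follows that $\Lambda(\kappa)=h(-i\kappa)$ is invariant under the orthogonal group of $h_2$ for small $\kappa$. By analyticity this holds for all $\kappa$.

Choose nonzero $\kappa,\kappa'$ with $h_2(\kappa)=h_2(\kappa')$, where $\kappa$ has irrational direction and $\kappa'$ lies in the hyperplane of Lemma 7. Then $\Lambda(r\kappa)=\Lambda(r\kappa')$ for all $r>0$. Since $\mu$ is bounded, $|\kappa|=|\kappa'|$. Hence $\mu(r\kappa)=\mu(r\kappa')$ for all $r>0$. As $r\to\infty$ this contradicts parts 2 and 3 of Lemma 7. ∎

The function $h$ is even and has a nondegenerate minimum at $0$. So for each unit vector $\omega$, the equation $h(r\omega)=\lambda_0+\rho^2$ has an odd holomorphic solution $r=r_\omega(\rho)$ with real Taylor coefficients and $r_\omega'(0)>0$. We shrink $\delta=\delta(U)$ so that $r_\omega(\rho)$ and $\psi_{r_\omega(\rho)\omega}$ are holomorphic in $|\rho|<\sqrt\delta$ for all $\omega$.

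Theorem 2 now follows from Lemma 8, Proposition 5 and the next result.

**Proposition 9.** Let $V\in L^\infty$ be real and compactly supported. If $S(\lambda)=1$ a.e. on a nonempty open interval $\mathcal I'\subset\mathcal I$, then $V=0$.

*Proof.* For $f,g\in L^2_{\rm loc}$ put
$$\mathcal A(z;f,g)=\int g\,(V-VR(z)V)f\,dx.$$
For real $\eta$, the function $\overline{\psi_\eta}$ is a multiple of $\psi_{-\eta}$, and $\Sigma_\lambda=-\Sigma_\lambda$. So (2.1) and (2.3) give $\mathcal A(\lambda+i0;\psi_\xi,\psi_\eta)=0$ for a.e. $\lambda\in\mathcal I'$ and all $\xi,\eta\in\Sigma_\lambda$.

**Step 1: continuation below the spectrum.** Fix unit vectors $\omega,\omega'$ and set
$$F(\rho)=\mathcal A\big(\lambda_0+\rho^2;\psi_{r_\omega(\rho)\omega},\psi_{r_{\omega'}(\rho)\omega'}\big).$$
The spectrum of $H$ below $\lambda_0$ is discrete, so $F$ is meromorphic in $\{|\rho|<\sqrt\delta,\ \operatorname{Im}\rho>0\}$.

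The operator $M(z)$ is norm continuous up to $\mathcal I$ from above. Indeed,
$$vR_0(z)E_0(\mathcal I)v=\int_{\mathcal I}\frac{Z_\lambda^*Z_\lambda}{\lambda-z}\,d\lambda$$
has a density that is smooth on $\mathcal I$, and the rest of $M(z)$ is holomorphic across $\mathcal I$. Choose $\lambda\in\mathcal I'$ with $M(\lambda)$ invertible. Near $\rho=\sqrt{\lambda-\lambda_0}$, the function $F$ is continuous up to the real axis and vanishes on it. Hence $F\equiv0$.

The function $\Lambda$ is concave, with a nondegenerate maximum $\lambda_0$ at $0$. So for $\lambda<\lambda_0$, each ray $\mathbb R_+\omega$ contains exactly one point $\kappa(\lambda,\omega)$ at which $\Lambda=\lambda$, and this point is analytic in $\lambda$.

For small $\sigma>0$, the number $r_\omega(i\sigma)$ is purely imaginary. Thus $\psi_{r_\omega(i\sigma)\omega}$ is a nonzero multiple of $\varphi_{\kappa(\lambda_0-\sigma^2,-\omega)}$. Since $F(i\sigma)=0$, the function
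$$\lambda\mapsto\mathcal A\big(\lambda;\varphi_{\kappa(\lambda,-\omega)},\varphi_{\kappa(\lambda,-\omega')}\big)$$
vanishes just below $\lambda_0$. It is meromorphic near $(-\infty,\lambda_0)$, so it vanishes identically. As $\omega,\omega'$ were arbitrary,
$$\int V\varphi_\kappa\varphi_{\kappa'}=\int V\varphi_{\kappa'}\,R(\lambda)V\varphi_\kappa\qquad\text{whenever }\Lambda(\kappa)=\Lambda(\kappa')=\lambda<\min\sigma(H). \tag{5.2}$$

**Step 2: the limit $\lambda\to-\infty$.** Fix an irrational $\omega$ and a vector $\eta\perp\omega$. For large $r$ take
$$\kappa=r\omega,\qquad\kappa'=\eta-(r+s)\omega.$$
By Lemma 7, $\Lambda(\kappa)-\Lambda(\kappa')=2rs+s^2+O(1)$. The intermediate value theorem gives $s=O(1/r)$ with
$$\Lambda(\kappa')=\Lambda(\kappa)=:\lambda=-r^2+O(1).$$
By Lemma 7 again, $\varphi_\kappa\varphi_{\kappa'}=e^{(\eta-s\omega)\cdot x}b_\kappa b_{\kappa'}\to e^{\eta\cdot x}$ in $L^1_{\rm loc}$. So the left side of (5.2) tends to $\int Ve^{\eta\cdot x}\,dx$ as $r\to\infty$.

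For the right side, put $\theta=(r-1)\omega$. The operator $e^{-\theta\cdot x}(-\Delta-\lambda)^{-1}e^{\theta\cdot x}$ is convolution with a positive kernel of integral $(-\lambda-|\theta|^2)^{-1}=O(1/r)$. Since $U+V$ is bounded, a Neumann series gives
$$\|e^{-\theta\cdot x}R(\lambda)e^{\theta\cdot x}\|_{2\to2}=O(1/r).$$
The functions
$$Ve^{-\theta\cdot x}\varphi_\kappa=Ve^{\omega\cdot x}b_\kappa,\qquad Ve^{\theta\cdot x}\varphi_{\kappa'}=Ve^{(\eta-(1+s)\omega)\cdot x}b_{\kappa'}$$
stay bounded in $L^2$. So the right side of (5.2) is $O(1/r)$.

Therefore $\int Ve^{\eta\cdot x}\,dx=0$ for every $\eta$ orthogonal to some irrational vector. Since $d\ge2$, these $\eta$ are dense in $\mathbb R^d$. The Fourier–Laplace transform of $V$ is entire, so it vanishes identically, and $V=0$. ∎
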